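\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}
\newcommand{\bF}{\mathbf F}\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\rg}{\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
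\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\inte}{int}

\title[The endpoint anisotropic Michael-Simon inequality]{The endpoint anisotropic Michael-Simon inequality and its range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the $L^{m/(m-1)}$ norm of the multiplicity of an $m$-varifold by its anisotropic first variation, in every dimension and codimension, for anisotropies $C^1$-close to the area. Closeness cannot be relaxed to the rank condition (AC1); this answers a question of De Philippis, Gennaioli, Pigati and Rindler. We also show that (AC1) is necessary for the Michael-Simon inequality outside a nowhere dense set of anisotropies, and that the inequality fails for some smooth, uniformly polyconvex anisotropies.
\end{abstract}

\maketitle

\section{Introduction}

The classical proof of the Michael-Simon inequality~\cite{MS} rests on a monotonicity identity that is special to the area~\cite{All}. Its anisotropic version therefore remained open until this year. Fix $2\le m<N$. An \emph{anisotropy} is a function $\Psi\in C^1(\G(N,m),(0,\infty))$, and $B_\Psi$ denotes its stress tensor. Let $V=v(M,\theta)$ be a rectifiable $m$-varifold in $\R^N$ with finite mass and finite first variation $\delta_\Psi V$. The inequality in question is
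\begin{equation}\label{MS}
\|V\|(\R^N)\le C\,\cH^m(M)^{\frac1m}\,|\delta_\Psi V|(\R^N),
\end{equation}
together with its consequence
\begin{equation}\label{iso}
\|V\|(\R^N)^{\frac{m-1}m}\le C\,|\delta_\Psi V|(\R^N)\qquad\text{when }\theta\ge1 .
\end{equation}
For $\Psi$ close to the area, De Philippis and Pigati~\cite{DP} proved \eqref{MS} for surfaces in $\R^3$, following ideas of Almgren, and Firester and Tsiamis~\cite{FT1} proved it for surfaces in $\R^N$. Using the work of Gennaioli and Rindler~\cite{GR}, Firester and Tsiamis~\cite{FT2} then treated all dimensions, as well as all convex anisotropies in codimension one.

The strongest result so far is due to De Philippis, Gennaioli, Pigati and Rindler~\cite[Theorems 1.1, 1.4 and 1.6]{DGPR}. They prove \eqref{MS} under the first half of the atomic condition of~\cite{DDG}:
\begin{equation}\tag{AC1}
\text{every convex combination of the matrices $B_\Psi(T)$ has rank at least $m$.}
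\end{equation}
They also find an exponent $p=p(\Psi)>1$ for which, after optimizing their scale parameter,
\begin{equation}\label{weak}
\|\theta\|_{L^{p,\infty}(\cH^m)}\le C\,\|V\|(\R^N)^{1-\beta}\,|\delta_\Psi V|(\R^N)^{\beta},\qquad \beta=\tfrac{m(p-1)}p .
\end{equation}
They ask whether such bounds reach the endpoint $p=\frac m{m-1}$, where $\beta=1$ \cite[Remark 1.5]{DGPR}.

We prove the endpoint bound, with the strong norm, under the hypothesis of~\cite{FT1} and in every dimension.

\begin{theorem}\label{thm:endpoint}
There are $\ve_0>0$ and $C<\infty$, depending only on $N$ and $m$, such that if $\sup_T\|B_\Psi(T)-T\|\le\ve_0$, then every rectifiable $m$-varifold $V=v(M,\theta)$ of finite mass satisfies
\[
\Bigl(\int_M\theta^{\frac m{m-1}}\,d\cH^m\Bigr)^{\frac{m-1}m}\le C\,|\delta_\Psi V|(\R^N).
\]
\end{theorem}

H\"older's inequality recovers \eqref{MS}. The exponent is dictated by scaling, and for $M$ a plane the statement is the Sobolev inequality for $BV$ functions. For general (AC1) anisotropies, the answer to the question of~\cite{DGPR} is negative, and no exponent $p>1$ works for all of them. Below, an inequality \emph{fails} if for every $C$ it is violated by a compactly supported integral varifold.

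\begin{theorem}\label{thm:exponent}
For all $2\le m<N$ and every $p>1$, there is a smooth anisotropy satisfying \textup{(AC1)} for which \eqref{weak} fails.
\end{theorem}

De Philippis and Pigati ask for which anisotropies a Michael-Simon inequality holds~\cite[Question 1.1]{DP}. For \eqref{MS}, we determine this class up to a nowhere dense set.

\begin{theorem}\label{thm:converse}
The inequality \eqref{MS} fails on a $C^1$-open set of anisotropies whose closure consists exactly of those violating \textup{(AC1)}. Hence $\Psi$ satisfies \textup{(AC1)} if and only if \eqref{MS} holds for all anisotropies in a $C^1$ neighborhood of $\Psi$.

If some convex combination of the $B_\Psi(T)$ has rank at most $m-2$, then $\Psi$ also lies in the closure of an open set on which \eqref{iso} fails.
\end{theorem}

In codimension one, convexity implies \eqref{MS} by~\cite{FT2}. In higher codimension, even uniform polyconvexity does not.

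\begin{theorem}\label{thm:polyconvex}
Let $N\ge5$ and $2\le m\le N-2$. There is a smooth, uniformly convex norm on $\bigwedge_m\R^N$ whose restriction to unit simple $m$-vectors is an anisotropy for which \eqref{MS} fails. If $m\ge3$, then \eqref{iso} fails as well.
\end{theorem}

Polyconvex anisotropies violating (AC1) were first found by Jakimiuk, Kolasi\'nski and Le\'sniak~\cite{JKL}, for $N-m\ge3$. As they do, we start from an inner product on $\bigwedge_m\R^N$.

\begin{remark}
Three questions are not settled here. We do not know whether Theorem~\ref{thm:endpoint} holds for all convex anisotropies in codimension one. We do not decide \eqref{MS} on the nowhere dense set left by Theorem~\ref{thm:converse}. Finally, our examples do not contradict the weaker inequality \eqref{iso} when the least rank in (AC1) is exactly $m-1$, which is the only way (AC1) can fail for surfaces.
\end{remark}

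\subsection{Strategy of the proof}
Theorem~\ref{thm:endpoint} comes from a monotonicity formula in integrated form. Let $\rho$ be the Gaussian average of the energy measure at scale $r$, and let $v$ be the average stress. In Section~\ref{sec:mono} we find a concave weight $g$ such that
\[
r^{(p-1)(N-m)}\int\rho^p\,g(v)\,dx,\qquad p=\tfrac m{m-1},
\]
increases with $r$, up to an error that a Hardy inequality makes integrable over all scales. The use of the heat flow and of the convexity of $|v|^2$ is due to~\cite{GR}. The spectral cutoff and the integration by parts in Lemma~\ref{lem:flat} are taken from the entropy estimate of~\cite{DGPR}. By themselves, these tools only reach $p$ close to $1$. We use them where $v$ is nearly a projection, and elsewhere we perturb an exact identity for the area. Heat-flow monotonicity of $L^p$ norms goes back to~\cite{BCT} and was applied to limiting Sobolev inequalities in~\cite{St}. For a perturbative result on full-dimensional measures, see~\cite{ADHRS}.

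The counterexamples are easy to write down as diffuse stress fields, and the difficulty is to make them rectifiable. In Section~\ref{sec:poly} we show that, for generic $\Psi$, a slowly varying divergence-free stress field can be replaced by an exactly stationary polyhedral varifold. The argument uses a generic rigidity lemma in the spirit of~\cite{Lov,Tay}. Polyhedral chains with prescribed tangent planes, without a stationarity constraint, are constructed in~\cite{DLY}. Section~\ref{sec:proofs} contains the proofs of the four theorems.

\section{Preliminaries}

We identify a plane $T\in\G(N,m)$ with its orthogonal projection. The Hilbert-Schmidt, operator and nuclear norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_*$. By~\cite[Lemma A.2]{DDG},
\[
[\delta_\Psi V](X)=\int\la B_\Psi(T),\nabla X\rg\,dV,\qquad B_\Psi(T)=\Psi(T)\,T+T^\perp\,d\Psi(T)\,T ,
\]
where $d\Psi=D\Psi+D\Psi^t$. Define
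\[
\cN_T:=T^\perp\,\R^{N\times N}\,T,\qquad \cS_T:=\R T\oplus\cN_T,\qquad \Pi_\Psi(T):=B_\Psi(T)/\Psi(T)\in T+\cN_T .
\]
The set $T+\cN_T$ consists of all idempotents with kernel $T^\perp$. Let $K_\Psi$ be the convex cone generated by the $B_\Psi(T)$. Its nonzero elements have positive trace, and (AC1) says that they have rank at least $m$. By compactness, (AC1) is $C^1$-open.

\subsection{Some elementary lemmas}
We use two facts repeatedly. First, $\Psi\mapsto B_\Psi(T)$ is a linear isomorphism from $1$-jets at $T$ onto $\cS_T$. Hence, at finitely many given planes, we can make arbitrary small changes to $B_\Psi(T)\in\cS_T$ by adding to $\Psi$ a smooth function that is small in $C^2$. We call this a \emph{small smooth perturbation}. Second, a matrix $L$ is orthogonal to $\cN_T$ exactly when it maps $T$ into itself. If this holds for an open set of planes, then $L$ is scalar. Hence the spaces $\cS_T$, for $T$ in any nonempty open set, span $\R^{N\times N}$.

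\begin{lemma}\label{lem:bump}
Let $T_1,\dots,T_k$ be distinct and let $E_i\in\cN_{T_i}$ satisfy $\|E_i\|_*<s$. There is a smooth $\psi$, arbitrarily small in $C^0$, such that $\Pi_{e^\psi\Psi}-\Pi_\Psi$ equals $E_i$ at $T_i$ and has nuclear norm less than $s$ everywhere.
\end{lemma}
\begin{proof}
The difference is $T^\perp d\psi(T)T$. In a chart $x$ centered at $T_i$, let $\ell$ be the linear function that produces $E_i$ at $x=0$. Take $\psi=t\tanh(\ell(x)/t)\,\phi(x/\sqrt t)$, where $0\le\phi\le1$ is a cutoff equal to $1$ near $0$. Its differential is $\ell$ at $0$, and is $c(x)\ell+O(\sqrt t)$ with $0\le c\le1$ elsewhere. Add these functions over $i$ and take $t$ small.
\end{proof}

\begin{lemma}\label{lem:interior}
Let $A=\sum_i\lambda_i\Pi_\Psi(T_i)\ne0$, with $\lambda_i>0$ and distinct $T_i$.
\begin{enumerate}[(i)]
\item If $\sum_i\cS_{T_i}=\R^{N\times N}$, then $A\in\inte K_{\Psi'}$ for arbitrarily small smooth perturbations $\Psi'$.
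\item In general, $A\in\inte K_{\Psi'}$ for anisotropies $\Psi'$ arbitrarily $C^1$-close to $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose $N^2$ further planes $T'_j$, one at a time, so that some basis of $\R^{N\times N}$ has one element in each $\cS_{T'_j}$. Generic elements of these spaces then form a basis. So after a small smooth perturbation fixing the $B_\Psi(T_i)$, the $B_\Psi(T_j')$ form a basis. Write their sum $A_1$ as $\sum_i\lambda_iR_i/\Psi(T_i)$ with $R_i\in\cS_{T_i}$. Now change each $B_\Psi(T_i)$ by $-tR_i$, for small $t>0$, keeping the $B_\Psi(T'_j)$. In the new cone, $A-tA_1$ is an element and $tA_1$ is an interior point.

(ii) The idempotents with the same range as $\Pi_1:=\Pi_\Psi(T_1)$ form an affine space, and their kernels fill an open set. So we can choose finitely many such idempotents $\Pi_1\pm Z_j\in T_j^\pm+\cN_{T_j^\pm}$, with $Z_j$ arbitrarily small, so that all the planes $T_j^\pm,T_i$ are distinct and the $\cS_{T_j^\pm}$ span $\R^{N\times N}$. By Lemma~\ref{lem:bump}, a $C^1$-small change of $\Psi$ achieves $\Pi_\Psi(T_j^\pm)=\Pi_1\pm Z_j$ and fixes the $\Pi_\Psi(T_i)$. Since $\Pi_1$ is the mean of the $\Pi_1\pm Z_j$, part (i) applies.
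\end{proof}

\begin{lemma}\label{lem:AC1}
If $\|\Pi_\Psi(T)-T\|_*<2\sqrt2$ for all $T$, then $\Psi$ satisfies \textup{(AC1)}.
\end{lemma}
\begin{proof}
Let $P$ be an orthogonal projection of rank $N-m+1$. Its range meets $T$ nontrivially, so $TPT|_T$ has eigenvalues $1=\lambda_1\ge\dots\ge\lambda_m\ge0$. For some $j\ge2$ we have $\|T^\perp PT\|^2=\lambda_j(1-\lambda_j)$. As $(1+\lambda)^2-8\lambda(1-\lambda)=(1-3\lambda)^2$,
\[
\tr(PT)\ge1+\lambda_j\ge2\sqrt2\,\|T^\perp PT\| .
\]
Hence $\la P,\Pi_\Psi(T)\rg>0$ for all $T$. But a matrix $A$ of rank less than $m$ has $AP=0$ for some such $P$.
\end{proof}

If $\tau$ is a unit $m$-vector orienting $T$, write $L\tau:=\frac d{dt}\big|_{t=0}\bigwedge_m(I+tL)\tau$. The map $L\mapsto L\tau$ has kernel $\cS_T^\perp$, so its image $\mathcal T_\tau$ has dimension $1+m(N-m)$.

\begin{lemma}\label{lem:planes}
If $N\ge5$ and $2\le m\le N-2$, there are planes $T_1,\dots,T_k$, oriented by $\tau_1,\dots,\tau_k$, such that:
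\begin{enumerate}[(a)]
\item only scalar matrices map every $T_i$ into itself;
\item for each $i$, the $\tau_j$ with $j\ne i$ are linearly independent modulo $\mathcal T_{\tau_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Simple $m$-vectors span $\bigwedge_m\R^N$, so (b) holds generically when $k\le k_{N,m}:=\binom Nm-m(N-m)$. Condition (a) holds generically if it holds once. It therefore suffices to achieve (a) with $k\le k_{N,m}$. Passing to orthogonal complements, we may assume $2m\le N$.

For $(N,m)=(5,2)$ we have $k_{5,2}=4$. Take the planes spanned by
\[
\{e_1,e_2\},\quad\{e_3,e_4\},\quad\{e_1+e_3,\,e_5\},\quad\{e_2+e_4,\,e_1+e_2+e_5\}.
\]
A matrix preserving them preserves the lines $T_3\cap(T_1+T_2)$ and $T_4\cap(T_1+T_2)$. So it is a scalar $\lambda$ on $e_1,e_3$ and a scalar $\lambda'$ on $e_2,e_4$. It sends $e_5$ to some $ce_5+c'(e_1+e_3)$, and preserving $T_4$ forces $c'=0$ and $\lambda=\lambda'=c$.

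For $N=2m\ge6$ we have $k_{N,m}\ge5$. Take the two factors of $\R^m\times\R^m$ and the graphs of $I$, of $\operatorname{diag}(1,\dots,m)$, and of the matrix with all entries $1$.

To pass from $N$ to $N+1$, add two planes that meet only at $0$ and do not lie in $\R^N$. The old planes span $\R^N$ by (a). So a matrix preserving them is a scalar plus some $a\otimes e_{N+1}$, and the new planes force $a=0$. Finally, $k_{N+1,m}-k_{N,m}=\binom N{m-1}-m\ge2$.
\end{proof}

\subsection{Gaussian averages and a Hardy inequality}\label{sec:gauss}
Here and in Section~\ref{sec:mono}, we set $p:=\frac m{m-1}\in(1,2]$. We assume that $V$ has compact support and that $|\Pi_\Psi(T)-T|\le\ve\le\frac14$ for all $T$. Let $T_y$ be the tangent plane at $y$, and put
\[
\mu:=\Psi(T_y)\|V\|,\qquad \Pi:=\Pi_\Psi(T_y),\qquad \bF:=\Div(\Pi\mu)=-\delta_\Psi V .
\]
Let $\Phi_r(x):=(2\pi r^2)^{-N/2}e^{-|x|^2/2r^2}$ and $D_k:=r\partial_k$. We form $\dv$ and $\Delta$ with these scaled derivatives, so that $r\partial_r\Phi_r=\Delta\Phi_r$, and we sum over repeated indices. Set $\rho:=\Phi_r*\mu$. For fixed $x$, let $\E$ be the expectation in $y$ for the probability measure $\Phi_r(x-y)\,d\mu(y)/\rho(x)$. Define
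\[
v:=\E\Pi,\quad b:=D\log\rho=\E\tfrac{y-x}r,\quad z:=\tfrac{y-x}r-b,\quad \Gamma:=\E[z\otimes z],\quad h:=\frac{r\,\Phi_r*\bF}\rho .
\]
Then $\E z=0$ and $\tr v=m$. Differentiating under the integral gives
\begin{equation}\label{cumulants}
Db=\Gamma-I,\qquad D_kv=\E[\Pi z_k],\qquad D_{jk}v=\E[(\Pi-v)z_jz_k].
\end{equation}
Put $\xi:=\E[\Pi z]$ and $\xi^*:=\E[\Pi^tz]$, so that $\xi_j=D_kv_{jk}$ and $\xi^*_k=D_jv_{jk}$. The definition of $\bF$ becomes
\begin{equation}\label{balance}
vb+\xi=h .
\end{equation}
We integrate with the weight
\begin{equation}\label{ibp}
\cI[f]:=r^{(p-1)(N-m)}\int_{\R^N}\rho^pf\,dx,\qquad\text{so that}\qquad \cI[D_kf]=-p\,\cI[b_kf].
\end{equation}
Since $\mu$ has compact support, $\rho$ has Gaussian decay, and all integrals and integrations by parts below are justified.

The error terms are measured by
\[
a_r(x):=\frac1r\int e^{-\lambda|x-y|/r}\,d\mu(y),\qquad s_r(x):=\int e^{-|x-y|/r}\,d|\bF|(y),\qquad \lambda:=\frac{p-1}2 .
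\]

\begin{lemma}\label{lem:hardy}
For every $x\in\R^N$, we have $\displaystyle\int_0^\infty a_r\,(a_r+s_r)^{p-2}\,\frac{dr}r\le C\,|\bF|(\R^N)^{p-1}$.
\end{lemma}
\begin{proof}
Take $x=0$. For $t>0$, let $R=(|y|^2+t^2)^{1/2}$ and $\omega=y/R$. The field $X=e^{-R/r}\omega$ has
\[
\nabla X=e^{-R/r}\Bigl(\frac{I-\omega\otimes\omega}R-\frac{\omega\otimes\omega}r\Bigr),\qquad \la\Pi,I-\omega\otimes\omega\rg\ge m-1-\ve\ge\tfrac12 .
\]
Testing the first variation with $X$ and letting $t\downarrow0$ gives $\int|y|^{-1}e^{-|y|/r}d\mu\le C(a_r+s_r)$. Treating $|y|\le r$ and $|y|>r$ separately, we deduce
\[
J(r):=\int_0^ra_t\,\frac{dt}t=\int\frac{e^{-\lambda|y|/r}}{\lambda|y|}\,d\mu(y)\le C(a_r+s_r).
\]
In particular $J(\infty)\le C|\bF|(\R^N)$. As $p\le2$, the integral in the statement is at most $C\int_0^\infty J^{p-2}J'\,dr\le CJ(\infty)^{p-1}$.
\end{proof}

\section{A monotonicity formula along the heat flow}\label{sec:mono}

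For parameters $\alpha,\kappa\in(0,\frac12]$, define
\[
u(v):=\kappa+m-|v|^2,\qquad g(v):=u(v)^\alpha,\qquad \cE(r):=\cI[g(v)].
\]

\begin{proposition}\label{prop:mono}
There are $\alpha,\kappa,\ve,C$, depending only on $N$ and $m$, such that
\[
r\,\cE'(r)\ge-C\int a_r\,(a_r+s_r)^{p-2}\,d|\bF|\qquad\text{for all }r>0 .
\]
\end{proposition}

Until the end of the proof, $C$ depends on $N$ and $m$ but not on $\alpha$ or $\kappa$. We always take $\ve$ small in terms of $N$ and $\kappa$. Both $\Pi$ and $v$ lie in the $\ve$-neighborhood of the convex hull of $\G(N,m)$. On this convex set, $\kappa/2\le u\le m+1$ and $g$ is concave. The matrix $\cG_{jk}:=-g''(v)[D_jv,D_kv]$ is therefore positive semidefinite, with trace
\begin{equation}\label{G}
\cG=g\Bigl(\alpha(1-\alpha)\frac{|Du|^2}{u^2}+2\alpha\frac{|Dv|^2}u\Bigr).
\end{equation}
Concavity also gives
\begin{equation}\label{w}
w:=g(v)+\tfrac1p\,g'(v)[\Pi-v]\ \ge\ \bigl(1-\tfrac1p\bigr)g(v)+\tfrac1p\,g(\Pi)\ \ge\ \frac gm .
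\end{equation}
Set $\cM:=\E[w|z|^2]$, so that $\cM\ge\frac gm\tr\Gamma$. By \eqref{cumulants} and the chain rule, every matrix $S=S(x)$ satisfies
\begin{equation}\label{wS}
\E[w\,z\cdot Sz]=g\,\la S,\Gamma\rg+\tfrac1p\,S_{jk}(D_{jk}g+\cG_{jk}).
\end{equation}

\begin{lemma}\label{lem:derivative}
We have $\dfrac{r\cE'}{p-1}=\cI\Bigl[\cM-mg+\dfrac{\cG}{p(p-1)}\Bigr]$.
\end{lemma}
\begin{proof}
The heat equation gives $r\partial_r\log\rho=\dv b+|b|^2$ and $r\partial_rv=\Delta v+2b_kD_kv$. Hence
\[
r\cE'=\cI\bigl[(p-1)(N-m)g+pg(\dv b+|b|^2)+\Delta g+\cG+2b\cdot Dg\bigr].
\]
By \eqref{ibp}, $\cI[pg|b|^2]=-\cI[g\dv b+b\cdot Dg]$ and $\cI[b\cdot Dg]=-\frac1p\cI[\Delta g]$. Since $\dv b=\tr\Gamma-N$,
\[
r\cE'=\cI\bigl[(p-1)\bigl(g(\tr\Gamma-m)+\tfrac1p\Delta g\bigr)+\cG\bigr].
\]
Now use \eqref{wS} with $S=I$.
\end{proof}

We split $\cM-mg$ with a slowly varying cutoff. Fix a smooth $\phi:\R\to[0,\infty)$ with $\phi=0$ on $(-\infty,1]$, $0\le\phi'\le1$ and $\phi(t)\ge t-2$. Put $\chi:=\exp\bigl(-\alpha\,\phi(\log(u/\kappa))\bigr)\in(0,1]$. Then
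\begin{equation}\label{chi}
\chi=1\ \text{ where }u\le2\kappa,\qquad |D\chi|\le\chi\,\frac{|Dg|}g,\qquad \chi u\le C\kappa^\alpha .
\end{equation}
The errors will be of two kinds:
\[
\cZ:=\chi g|Dv|^2+\frac{|Dg|^2}g,\qquad \cY:=|h|\,\bigl(g|b|+|Dg|\bigr).
\]
By \eqref{G} and \eqref{chi},
\begin{equation}\label{Z}
\cZ\le\bigl(C\kappa^\alpha/\alpha+2\alpha\bigr)\,\cG .
\end{equation}

\subsection{Bounds near the Grassmannian}
Fix a smooth nondecreasing $\psi:[0,\infty)\to[0,1]$ that vanishes only at $0$ and equals $1$ on $[(2N)^{-2},\infty)$. Let $q:=\psi(v^tv)$ and $Q:=q^2$. Then $0\le Q\le I$, $|Dq|\le C|Dv|$ and $|qb|\le C|vb|$. We claim that, for some $c_\kappa>0$ independent of $\ve$,
\begin{equation}\label{trQ}
\tr Q\ge m\ \text{ everywhere},\qquad \tr Q\ge m+c_\kappa\ \text{ where }u\ge2\kappa .
\end{equation}
Indeed, the eigenvalues $1\ge\lambda_1\ge\dots\ge\lambda_N\ge0$ of $\E T_y$ have sum $m$, and they are within $\ve$ of the singular values of $v$. Thus $\lambda_m\ge1/N$, which gives the first bound. For the second, note that
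\[
m-|\E T_y|^2=\sum_i\lambda_i(1-\lambda_i)\le2\sum_{i>m}\lambda_i\le2N\lambda_{m+1}.
\]
So $\lambda_{m+1}\ge\kappa/4N$ where $u\ge2\kappa$.

\begin{lemma}\label{lem:flat}
We have $\cI[\chi(\cM-mg)]\ge\cI[\chi g(\tr Q-m)-C\cZ-C\cY]$.
\end{lemma}
\begin{proof}
Since $w\ge0$ and $0\le Q\le I$, \eqref{wS} and \eqref{cumulants} give
\[
\cM\ge\E[w\,z\cdot Qz]\ge g\tr Q+g\,Q_{jk}D_jb_k+\tfrac1p\,Q_{jk}D_{jk}g .
\]
Multiply by $\chi$ and integrate. For the last term, \eqref{ibp} and \eqref{chi} yield
\[
\tfrac1p\cI[\chi Q_{jk}D_{jk}g]=-\cI\bigl[\chi\,Qb\cdot Dg+\tfrac1pD_j(\chi Q_{jk})D_kg\bigr]\ge-C\,\cI\bigl[\cZ+\chi g|vb|^2\bigr].
\]
For the middle term, two applications of \eqref{ibp} show that vector fields $Y$ satisfy
\[
p\,\cI[Y_jY_kD_jb_k]=\cI\bigl[D_jY_k\,D_kY_j-(\dv Y+p\,b\cdot Y)^2\bigr].
\]
We sum this over the columns $Y$ of $\sqrt{\chi g}\,q$, for which $|DY|^2\le C\cZ$. It follows that
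\[
\cI[\chi g\,Q_{jk}D_jb_k]\ge-C\,\cI\bigl[\cZ+\chi g|vb|^2\bigr].
\]
Finally, \eqref{balance} gives $|vb|^2\le|\xi|^2+2|h||vb|\le C|Dv|^2+C|h||b|$, so $\chi g|vb|^2\le C\cZ+C\cY$.
\end{proof}

\subsection{Bounds away from the Grassmannian}
The previous argument loses $Cg|Dv|^2$, and $\cG$ absorbs this only where $u$ is small. The next lemma avoids that loss, at the cost of a term of order $\ve$.

\begin{lemma}\label{lem:nonflat}
With $\zeta:=1-\chi$, we have $\cI[\zeta(\cM-mg)]\ge-\cI[3m\ve\,\zeta g+\ve\cG+C\cZ+C\cY]$.
\end{lemma}
\begin{proof}
As quadratic forms, $v\ge-\ve I$ and $I-v\ge-\ve I$. Write
\[
\cM=\E[w\,z\cdot vz]+\tfrac gm\la I-v,\Gamma\rg+\E\bigl[(w-\tfrac gm)\,z\cdot(I-v)z\bigr].
\]
By \eqref{w}, the last term is at least $-\ve\cM$. Using \eqref{wS} for the first, we get
\begin{equation}\label{nf1}
(1+\ve)\cM\ge g\la v,\Gamma\rg+\tfrac gm\la I-v,\Gamma\rg+\tfrac1p\,v_{jk}D_{jk}g-\ve\cG .
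\end{equation}
Let $\varphi:=\zeta g$. By \eqref{cumulants} and \eqref{balance},
\begin{align*}
\la v,\Gamma\rg-m&=v_{jk}D_jb_k=\dv h-\dv\xi-\xi^*\cdot b,\\
\dv\xi=\dv\xi^*&=\la I-v,\Gamma\rg-\E[z\cdot(I-\Pi)z].
\end{align*}
Multiply the first line by $\varphi$ and apply \eqref{ibp} to the terms $\dv h$ and $\xi^*\cdot b$. Since $1-\frac1p=\frac1m$, this gives
\begin{equation}\label{nf2}
\cI\bigl[\varphi\la v,\Gamma\rg+\tfrac\varphi m\la I-v,\Gamma\rg\bigr]
=\cI\bigl[m\varphi+\tfrac\varphi m\E[z\cdot(I-\Pi)z]+\tfrac1p\,\xi^*\cdot D\varphi-h\cdot(D\varphi+p\varphi b)\bigr].
\end{equation}
Integrating by parts in $k$ and using \eqref{balance} again,
\begin{equation}\label{nf3}
\cI[\zeta v_{jk}D_{jk}g]=-\cI\bigl[Dg\cdot\bigl(p\zeta h-(p-1)\zeta\xi+vD\zeta\bigr)\bigr].
\end{equation}
By \eqref{chi}, $|D\varphi|\le(\zeta+\chi)|Dg|$, and both $\chi|Dg||\xi^*|$ and $|Dg||D\zeta|$ are at most $C\cZ$. So \eqref{nf1}--\eqref{nf3} imply
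\[
(1+\ve)\,\cI[\zeta\cM]\ge\cI\bigl[m\varphi+\tfrac\varphi m\E[z\cdot(I-\Pi)z]-C\zeta|Dg|(|\xi|+|\xi^*|)-\ve\cG-C\cZ-C\cY\bigr].
\]
Set $\mathcal R:=\E|T_y^\perp z|^2$. Then $\E[z\cdot(I-\Pi)z]\ge\mathcal R-\ve\tr\Gamma$. Because $\E z=0$, we have $\xi=\E[(\Pi-I)z]$ and $\xi^*=\E[(\Pi^t-I)z]$. Hence $|\xi|+|\xi^*|\le4(\mathcal R+\ve\tr\Gamma)^{1/2}$, and Young's inequality gives
\[
C\zeta|Dg|(|\xi|+|\xi^*|)\le\tfrac\varphi m(\mathcal R+\ve\tr\Gamma)+C'\cZ .
\]
The terms in $\mathcal R$ cancel. The remaining loss is $\frac{2\ve}m\varphi\tr\Gamma\le2\ve\zeta\cM$. Therefore
\[
(1+3\ve)\,\cI[\zeta\cM]\ge\cI[m\zeta g-\ve\cG-C\cZ-C\cY],
\]
and we divide by $1+3\ve$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
Since $p(p-1)\le2$, Lemmas~\ref{lem:derivative}--\ref{lem:nonflat} give
\[
\frac{r\cE'}{p-1}\ge\cI\Bigl[g\bigl(\chi(\tr Q-m)-3m\ve\zeta\bigr)+\tfrac14\cG-C\cZ-C\cY\Bigr].
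\]
By \eqref{Z}, we can choose first $\alpha$ and then $\kappa$ so that $C\cZ\le\frac14\cG$. Now $\chi$ has a positive lower bound, and $\zeta$ vanishes where $u\le2\kappa$. By \eqref{trQ}, the first term is nonnegative once $\ve$ is small. Thus $r\cE'\ge-C\,\cI[\cY]$. From now on, constants may depend on $\alpha$ and $\kappa$.

By \eqref{cumulants}, $g|b|+|Dg|\le C\,\E|y-x|/r$. Jensen's inequality with exponent $m-1=\frac1{p-1}$ gives
\[
\rho^{p-1}\,\E\frac{|y-x|}r\le\Bigl(\int\Phi_r(x-y)\frac{|y-x|^{m-1}}{r^{m-1}}\,d\mu(y)\Bigr)^{p-1}\le C\,(r^{1-N}a_r)^{p-1}.
\]
We can estimate $\Phi_r*\bF$ directly, or after moving the divergence onto $\Phi_r$. This gives $|\Phi_r*\bF|\le Cr^{-N}\min\{s_r,a_r\}$. Collecting the powers of $r$,
\[
\cI[\cY]\le Cr^{-N}\int\min\{s_r,a_r\}\,a_r^{p-1}\,dx\le Cr^{-N}\int s_r\,a_r\,(a_r+s_r)^{p-2}\,dx .
\]
Write the first factor $s_r(x)$ as an integral in $y$, and use
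\[
a_r(x)\le e^{\lambda|x-y|/r}a_r(y),\qquad (a_r+s_r)(x)\ge e^{-|x-y|/r}(a_r+s_r)(y).
\]
The exponential factors multiply to $e^{-(1-\lambda-(2-p))|x-y|/r}=e^{-\lambda|x-y|/r}$, whose integral in $x$ is $Cr^N$. This proves the proposition.
\end{proof}

\section{Stationary polyhedral varifolds}\label{sec:poly}

Let $f$ be an $m$-simplex with direction $T_f$. For a facet $\sigma$ of $f$, let $E_\sigma$ be its direction, $|\sigma|$ its measure and $\nu_{f,\sigma}$ the outer conormal. For $B\in\cS_{T_f}$, the divergence theorem gives
\begin{equation}\label{facets}
\int_f\la B,\nabla X\rg\,d\cH^m=\sum_{\sigma\subset f}\int_\sigma X\cdot B\nu_{f,\sigma}\,d\cH^{m-1},\qquad B\nu_{f,\sigma}\in E_\sigma^\perp .
\end{equation}
Given a family of $(m-1)$-simplices, let $\cF$ be the space of finitely supported \emph{force systems} $(F_\sigma)_\sigma$ with $F_\sigma\in E_\sigma^\perp$. Let $\cF_0$ be the subspace where the \emph{total} $\sum_\sigma F_\sigma$ vanishes. Then
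\[
\partial(f,B):=\bigl(|\sigma|B\nu_{f,\sigma}\bigr)_{\sigma\subset f}\in\cF_0 .
\]
A linear functional on $\cF$ is a family $X_\sigma\in\R^N/E_\sigma$. We call it \emph{constant} if one vector represents every $X_\sigma$. That vector is unique as soon as the family contains all facets of some $m$-simplex. A subset of $\cF_0$ spans $\cF_0$ if and only if only constants annihilate it.

\subsection{Generic rigidity}
We use Rado's theorem in the following form~\cite{Rado,Lov}. For a finite family $(R_f)_{f\in\mathcal J}$ of subspaces of a vector space, the largest dimension spanned by a choice of vectors $r_f\in R_f$ is
\begin{equation}\label{rado}
\min_{\mathcal J'\subset\mathcal J}\Bigl(\dim\sum_{f\in\mathcal J'}R_f+|\mathcal J\setminus\mathcal J'|\Bigr).
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $n\ge n_0(N,m)$. Take $n+1$ points in $\R^N$, any $m+2$ of them affinely independent, and consider all simplices with these vertices. Then the systems $\partial(f,B_f)$ span $\cF_0$ for all choices $(B_f)\in\prod_f\cS_{T_f}$ outside a proper algebraic subset.
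\end{lemma}
\begin{proof}
It suffices to find one such choice. Let $R_f:=\partial(f,\cS_{T_f})$, which has dimension at most $d_0:=1+m(N-m)$.

\emph{Step 1: one simplex.} Suppose that $X$ annihilates $R_f$. Let $\lambda_i$ be the barycentric coordinates of $f$, and let $X_i\in\R^N$ represent $X$ on the facet $\{\lambda_i=0\}$. On that facet, $|\sigma|\nu_{f,\sigma}=-m|f|\nabla\lambda_i$. Hence
\[
\sum_iT_f^\perp X_i\otimes\nabla\lambda_i=0,\qquad \sum_iX_i\cdot\nabla\lambda_i=0 .
\]
The only linear relation among the $\nabla\lambda_i$ is that they sum to zero. So the $T_f^\perp X_i$ coincide, and some $Y\in T_f$ has $Y\cdot\nabla\lambda_i=X_i\cdot\nabla\lambda_i$ for all $i$. Thus the single vector $X_f:=Y+T_f^\perp X_0$ represents $X$ on all facets of $f$.

\emph{Step 2: the boundary of an $(m+1)$-simplex.} Suppose that $X$ annihilates $R_{f_i}$ for all its facets $f_i$. Let $\ell_i$ be the linear parts of its barycentric coordinates. The difference $X_{f_i}-X_{f_j}$ is parallel to $f_i\cap f_j$, so it is tangent to the simplex and is killed by $\ell_i$. Hence $\ell_i(X_{f_j}-X_{f_k})=0$ for all $i,j,k$, and the $X_{f_j}$ are equal.

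\emph{Step 3: a coloring.} For large $n$, the $m$-simplices can be colored with $d_0$ colors so that the following holds. For each color $c$ and each set $Y$ of $2m+2$ vertices, there is a set $Z$ of $m+1$ other vertices such that every $m$-simplex in $Y\cup Z$ with a vertex in $Z$ has color $c$. Indeed, color at random. Disjoint sets $Z$ give independent events of a fixed positive probability. So for given $c$ and $Y$ the probability of failure is exponentially small in $n$, while there are polynomially many pairs $(c,Y)$.

For each color, the $R_f$ of that color span $\cF_0$. To see this, let $X$ annihilate them, and let $f,f'$ have that color. Choose $Y$ containing their vertices. Exchange the vertices of $f$ for those of $Z$ one at a time. Each exchange takes place in an $(m+1)$-simplex whose facets all have the given color. By Step 2, $X_f=X_Z$, and likewise $X_{f'}=X_Z$. Every $(m-1)$-simplex is a facet of a simplex of that color, so $X$ is constant.

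\emph{Step 4.} Suppose that $\mathcal J'$ omits $k$ simplices. Then it omits at most $k/d_0$ of some color, so $\dim\sum_{\mathcal J'}R_f\ge\dim\cF_0-k$. The conclusion follows from \eqref{rado}.
\end{proof}

We now build a periodic complex. Recall that the Kuhn triangulation of $\R^n$ has $k$-dimensional faces with vertices
\[
z,\quad z+\mathbf 1_{I_1},\quad\dots,\quad z+\mathbf 1_{I_1}+\dots+\mathbf 1_{I_k},
\]
where $z\in\Z^n$ and the $I_j\subset\{1,\dots,n\}$ are disjoint and nonempty. Let $n\ge\max\{n_0,N\}$. Take an integer $N\times n$ matrix $G$ whose first $N$ columns are $e_1,\dots,e_N$, and which preserves the linear independence of any $m+1$ vectors in $\{0,1\}^n$. The last condition holds for generic real matrices and is invariant under $GL(N)$. So it excludes only a proper algebraic set of choices for the remaining columns.

Let $\cX$ consist of the images under $G$ of the $m$- and $(m-1)$-dimensional faces. These simplices may cross each other. The family $\cX$ is locally finite and invariant under the translations $\tau_z$, $z\in\Z^N$. Its $m$-simplices have a finite set $\mathcal T$ of directions. By taking $n$ large and choosing the columns of $G$ suitably, we can make $\mathcal T$ contain planes arbitrarily close to any finitely many given ones.

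Given $\Psi$, write $\partial f:=\partial(f,B_\Psi(T_f))$, and extend $\partial$ linearly to locally finite sums $\sum\theta_ff$. By \eqref{facets}, if $\theta_f\ge0$ and $\partial\sum\theta_ff=0$, then the corresponding varifold is stationary.

Call the image of the vertex set of a Kuhn $n$-simplex a \emph{cluster}. Any $m+2$ points of a cluster are affinely independent. Distinct $m$-simplices of a cluster have distinct directions, because the sum of their directions in $\R^n$ contains $m+1$ independent vectors of $\{0,1\}^n$. We say that $\Psi$ is \emph{rigid on $\cX$} if, for each cluster, the $\partial f$ span the space $\cF_0$ of that cluster. There are finitely many clusters up to translation. So rigidity is $C^1$-open, and by Lemma~\ref{lem:rigid} it can be achieved by an arbitrarily small smooth perturbation.

If $\Psi$ is rigid on $\cX$, then
\begin{equation}\label{onto}
\text{every element of $\cF_0(\cX)$ equals $\partial s$ for a finite sum $s$ with real coefficients.}
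\end{equation}
Indeed, a functional annihilating all $\partial f$ is constant on each cluster. Adjacent Kuhn simplices share an $m$-face, so the constants agree.

\subsection{From stress fields to varifolds}

\begin{proposition}\label{prop:discrete}
Let $\cC\subset\inte K_{\Psi_0}$ be compact. There are a complex $\cX$ and a $C^1$-open set $\mathcal U$, containing arbitrarily small smooth perturbations of $\Psi_0$, such that each $\Psi\in\mathcal U$ admits constants $\eta,C>0$ with the following property. Let $A\in C^1(\R^N;\R^{N\times N})$ and $\varrho:\R^N\to(0,\infty)$ satisfy
\[
A/\varrho\in\cC,\qquad \Div A=0,\qquad |\nabla A|\le\eta\varrho .
\]
Then there are multiplicities $\theta_f$, $f\in\cX$, with $C^{-1}\varrho\le\theta_f\le C\varrho$ on $f$ and $\partial\sum_f\theta_ff=0$.
\end{proposition}
\begin{proof}
By compactness, $\cC$ lies in the interior of the cone generated by finitely many $B_{\Psi_0}(T)$. This persists when the generators move slightly. So we can choose $\cX$ such that, for $\Psi=\Psi_0$,
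\[
\cC\subset\Omega:=\inte\operatorname{cone}\{B_\Psi(T):T\in\mathcal T\}.
\]
Let $\mathcal U$ be the set of $\Psi$ that satisfy this inclusion and are rigid on $\cX$. Fix $\Psi\in\mathcal U$.

Let $w=(G\mathbf 1_{I_1},\dots,G\mathbf 1_{I_m})$ run over the finitely many tuples with disjoint nonempty $I_j$. Let $P_w=\{\sum t_jw_j:0\le t_j\le1\}$, and let $B_w$ be the value of $B_\Psi$ at its direction. Let $s_w$ be the sum of the $m!$ simplices of $\cX$ that triangulate $P_w$. Every $m$-simplex of $\cX$ is a translate of a summand of some $s_w$.

In $\partial s_w$, the forces on interior facets cancel, and opposite sides of $P_w$ carry opposite forces. Hence $\partial s_w=\sum_j(\tau_{w_j}-1)F_j$, where $F_j\in\cF$ has total $|P_w|B_w\nabla t_j$. Abbreviate $\tau_k:=\tau_{e_k}$. Telescoping along a lattice path gives $\tau_{w_j}-1=\sum_k(\tau_k-1)q_{jk}$, where $q_{jk}$ is a finite combination of translations with coefficient sum $w_j\cdot e_k$. Therefore
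\[
|P_w|^{-1}\partial s_w=\sum_{k=1}^N(\tau_k-1)F_{w,k},\qquad\text{where $F_{w,k}$ has total }B_we_k .
\]
Fix a linear map $\iota:\R^N\to\cF$ such that $\iota(y)$ has total $y$. By \eqref{onto}, $F_{w,k}-\iota(B_we_k)=\partial s_{w,k}$ for finite sums $s_{w,k}$. Thus
\begin{equation}\label{cell}
\hat s_w:=\frac{s_w}{|P_w|}-\sum_k(\tau_k-1)s_{w,k}\qquad\text{satisfies}\qquad \partial\hat s_w=\sum_k(\tau_k-1)\,\iota(B_we_k).
\end{equation}

Choose smooth, positive, $1$-homogeneous functions $c_w$ on $\Omega$ with $\sum_wc_w(A)B_w=A$. They exist locally, since each point of $\Omega$ is a strictly positive combination of the spanning family $(B_w)$. They can be patched by a partition of unity on $\{\tr A=1\}$.

For $z\in\Z^N$, let $A^\flat(z)$ be the matrix whose $k$-th column is the integral of $Ae_k$ over the side $x_k=z_k+1$ of the cube $z+[0,1]^N$. The divergence theorem gives
\begin{equation}\label{discdiv}
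\sum_k\bigl(A^\flat(z)-A^\flat(z-e_k)\bigr)e_k=0 .
\end{equation}
Since $\varrho$ is comparable to $|A|$, it changes by a bounded factor over bounded distances, and $|A^\flat(z)-A(z)|\le C\eta\varrho(z)$. For small $\eta$, the numbers $c_w(z):=c_w(A^\flat(z))$ are thus defined and comparable to $\varrho(z)$, and $|c_w(z-e_k)-c_w(z)|\le C\eta\varrho(z)$. Define
\[
S:=\sum_{z,w}c_w(z)\,\tau_z\hat s_w=\sum_{z,w}c_w(z)\frac{\tau_zs_w}{|P_w|}-\sum_{z,w,k}\bigl(c_w(z-e_k)-c_w(z)\bigr)\tau_zs_{w,k}.
\]
By \eqref{cell} and \eqref{discdiv}, $\partial S=0$. On the right, the first sum gives every simplex a coefficient comparable to $\varrho$, and the second changes it by at most $C\eta\varrho$. This completes the proof for $\eta$ small.
\end{proof}

We will truncate these varifolds as follows. Let $x_f$ be the barycenter of $f$, let $\phi$ be a Lipschitz function, and let $V'$ be the varifold of a finite sum $\sum\theta'_ff$ with $\theta'_f\geq 0$. On each facet, subtract the vanishing force $\partial\sum\theta_ff$ multiplied by a value of $\phi$ on that facet. This gives
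\begin{equation}\label{truncate}
|\delta_\Psi V'|(\R^N)\le C\sum_f\Bigl(|\theta_f'-\phi(x_f)\theta_f|+\theta_f\operatorname*{osc}_f\phi\Bigr).
\end{equation}

\begin{proposition}\label{prop:tube}
Suppose that $\inte K_{\Psi_0}$ contains a matrix $A_0$ of rank $k<m$. Then \eqref{MS} fails on a $C^1$-open set containing arbitrarily small smooth perturbations of $\Psi_0$. If $k\le m-2$, then \eqref{iso} fails there too.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:discrete} with $\cC=\{A_0\}$, and fix $\Psi\in\mathcal U$. Write $x=x'+x''$ with $x'\in\ker A_0$ and $x''$ in the $k$-dimensional orthogonal complement. For small $t>0$, the field $A=\varrho A_0$ with $\varrho=\exp(-t\sqrt{1+|x'|^2})$ is admissible, since $\Div A=A_0\nabla\varrho=0$. Let $\theta_f$ be the resulting multiplicities.

Let $0\le\phi_0\le1$ be Lipschitz, equal to $1$ on $B_1$ and supported in $B_2$. For large $L$, let $V_L$ be the integral varifold with
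\[
\theta_f':=\lfloor L\,\phi_0(x_f''/L)\,\theta_f\rfloor .
\]
Only simplices with $|x_f''|\le2L$ and $|x_f'|\le C\log L$ occur. The rounding error is at most $\min\{1,L\theta_f\}$. Hence \eqref{truncate}, with $\phi=L\phi_0(x''/L)$, gives
\[
\|V_L\|(\R^N)\ge cL^{k+1},\qquad \cH^m(\operatorname{spt}\|V_L\|)+|\delta_\Psi V_L|(\R^N)\le CL^k(\log L)^N .
\]
As $L\to\infty$, \eqref{MS} would force $k+1\le k+\frac km$, that is, $k\ge m$. Likewise, \eqref{iso} would force $(k+1)\frac{m-1}m\le k$, that is, $k\ge m-1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
The hypothesis gives $|\Psi-1|\le\ve_0$ and $|\Pi_\Psi(T)-T|\le C\ve_0$. Multiplying $\theta$ by a cutoff at radius $R$ increases the total first variation by at most $C\|V\|(\R^N)/R$. So we may assume that $V$ has compact support, and Section~\ref{sec:mono} applies for small $\ve_0$.

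Since $\rho\le Cr^{-N}\mu(\R^N)$, we have $\cE(r)\le Cr^{-m(p-1)}\mu(\R^N)^p\to0$ as $r\to\infty$. Integrating Proposition~\ref{prop:mono} from $r$ to $\infty$ and using Lemma~\ref{lem:hardy}, we obtain
\[
\cE(r)\le C\,|\bF|(\R^N)^p\qquad\text{for all }r>0 .
\]
On the other hand, $\int\rho^p\,dx=\int\Phi_r*\rho^{p-1}\,d\mu$, and $\rho\ge cr^{-N}\mu(B_r(y))$ on $B_r(y)$. As $g$ is bounded below,
\[
\cE(r)\ge c\int\Bigl(\frac{\mu(B_r(y))}{r^m}\Bigr)^{p-1}d\mu(y).
\]
Letting $r\downarrow0$, Fatou's lemma gives $\int_M\theta^p\,d\cH^m\le C|\delta_\Psi V|(\R^N)^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Write $x=(x'',x')\in\R^{m-1}\times\R^d$, where $d=N-m+1\ge2$. Let $P$ be the projection onto $\R^d$, and fix a unit vector $e\in\R^{m-1}$. Let $K$ be the convex cone generated by the idempotents $T+E$ with $E\in\cN_T$ and $\|E\|_*<2\sqrt2$. The coordinate planes sum to a multiple of $I$, and their spaces $\cS_T$ span $\R^{N\times N}$. Hence $I\in\inte K$.

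For orthonormal $\omega,\vartheta\in\R^d$, put
\[
\mathbf t=\sqrt{\tfrac23}\,e+\sqrt{\tfrac13}\,\vartheta,\qquad \mathbf n=\sqrt{\tfrac13}\,e-\sqrt{\tfrac23}\,\vartheta,\qquad T=\operatorname{span}\bigl(\R^{m-1}\cap e^\perp,\ \omega,\ \mathbf t\bigr).
\]
Let $0<s<2\sqrt2$ and $t>0$. Average $T+s\,\mathbf n\otimes\mathbf t$ over $\vartheta$, and add $tI$. We obtain a matrix
\[
a(\omega)=a_0+a_1\,\omega\otimes\omega+a_2\,(P-\omega\otimes\omega)\in\inte K,
\]
where $a_0$ is constant and acts on $\R^{m-1}$, and
\[
a_1=1+t,\qquad a_2=\frac{1-\sqrt2s}{3(d-1)}+t .
\]
Set
\[
\gamma:=\frac{a_1+(d-1)a_2}{a_1}=\frac{(4-\sqrt2s)/3+dt}{1+t}>0 .
\]
Taking $s$ close to $2\sqrt2$ and $t$ small, we arrange that $\gamma<1-\frac1p$.

The field $A_*:=|x'|^{\gamma-d}a(x'/|x'|)$ is locally integrable. Away from $\{x'=0\}$, its divergence is
\[
\bigl[(\gamma-d)a_1+(d-1)(a_1-a_2)\bigr]\,|x'|^{\gamma-d-2}x'=0 .
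\]
For a test field $X$, the boundary term on $\{|x'|=r\}$ is $O(r^\gamma)$, since $\int_{\mathbb S^{d-1}}X(x'',r\omega)\cdot\omega\,d\omega=O(r)$. So $\Div A_*=0$ on $\R^N$. Mollifying at unit scale gives a smooth divergence-free field $A$ and a function $\varrho$ comparable to $(1+|x'|)^{\gamma-d}$, with
\[
A/\varrho\in\cC:=\operatorname{conv}\{a(\omega)\},\qquad |\nabla A|\le C\varrho .
\]
A dilation makes the last constant as small as we wish.

The compact set $\cC$ lies in the interior of the cone generated by finitely many of the idempotents $T_i+E_i$ defining $K$. After moving them slightly, we may assume that the $T_i$ are distinct. Lemma~\ref{lem:bump}, applied to the area, gives a smooth $\Psi_0$ with $\cC\subset\inte K_{\Psi_0}$. It satisfies (AC1) by Lemma~\ref{lem:AC1}. Proposition~\ref{prop:discrete} now provides a nearby smooth $\Psi$, still satisfying (AC1), and stationary multiplicities $\theta_f$ comparable to $(1+|x_f'|)^{\gamma-d}$.

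Let $V_L$ have multiplicities $\phi_0(x_f/L)\theta_f$, with a cutoff $\phi_0$ as in Proposition~\ref{prop:tube}. By \eqref{truncate},
\[
\|V_L\|(\R^N)\le CL^{m-1+\gamma},\qquad |\delta_\Psi V_L|(\R^N)\le CL^{m-2+\gamma}.
\]
Near $\{x'=0\}$, the multiplicity is at least $c$ on a set of $\cH^m$-measure at least $cL^{m-1}$. So \eqref{weak} would force
\[
\frac{m-1}p\le m-1+\gamma-\frac{m(p-1)}p,\qquad\text{that is,}\qquad\gamma\ge1-\frac1p ,
\]
a contradiction. Both sides of \eqref{weak} are $1$-homogeneous in $\theta$. Multiplying the finitely many multiplicities of $V_L$ by a large constant and rounding them therefore gives integral counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $\mathcal O$ be the interior of the set of anisotropies for which \eqref{MS} fails. The condition (AC1) is open and implies \eqref{MS} by~\cite{DGPR}. So no anisotropy in $\overline{\mathcal O}$ satisfies it.

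Conversely, suppose that $K_\Psi$ contains a matrix $A_0\ne0$ of rank $k<m$. By Lemma~\ref{lem:interior}(ii), $A_0\in\inte K_{\Psi_0}$ for some $\Psi_0$ arbitrarily close to $\Psi$. Proposition~\ref{prop:tube} gives $\Psi_0\in\overline{\mathcal O}$, and hence $\Psi\in\overline{\mathcal O}$. When $k\le m-2$, the same argument applies to \eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polyconvex}]
Take $T_i,\tau_i$ as in Lemma~\ref{lem:planes}. By (a), the spaces $\cN_{T_i}$ span the trace-free matrices, and the $\cS_{T_i}$ span $\R^{N\times N}$. We can therefore write
\[
A_0:=km\,e_1\otimes e_1=\sum_{i=1}^k(T_i+E_i),\qquad E_i\in\cN_{T_i}.
\]
The formula $\xi_i(L\tau_i):=\la T_i+E_i,L\rg$ defines a linear functional on $\mathcal T_{\tau_i}$, and $L=I$ shows that $\xi_i(\tau_i)=1$. By (b), it extends to $\bigwedge_m\R^N$ with $\xi_i(\tau_j)=0$ for $j\ne i$. Consider the inner-product norm
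\[
\varphi(\tau):=\Bigl(\sum_i\xi_i(\tau)^2+\Bigl|\tau-\sum_i\xi_i(\tau)\tau_i\Bigr|^2\Bigr)^{1/2}.
\]
It has $\varphi(\tau_i)=1$ and $d\varphi(\tau_i)=\xi_i$. The associated anisotropy $\Psi$ satisfies $\la B_\Psi(T),L\rg=d\varphi(\tau)[L\tau]$, as both sides give the first variation of a unit piece of $T$ under $I+tL$. Hence $\Pi_\Psi(T_i)=T_i+E_i$.

By Lemma~\ref{lem:interior}(i), a small smooth perturbation places the rank-one matrix $A_0$ in the interior of the cone. By Proposition~\ref{prop:tube}, a second such perturbation makes \eqref{MS} fail, and also \eqref{iso} if $m\ge3$. The unit simple $m$-vectors form a compact submanifold of the sphere. So the total perturbation extends to an even, $1$-homogeneous function on $\bigwedge_m\R^N$ that is smooth and $C^2$-small on the sphere. Adding it to $\varphi$ leaves a smooth, uniformly convex norm.
\end{proof}

\end{document}
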